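\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem*{theoA}{Theorem A}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theoint}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hbf}{\mathbf{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Res}{\mathcal{R}}
\DeclareMathOperator*{\avg}{avg}

\title[One-bubble resolution for co-rotational wave maps]{One-bubble resolution for co-rotational wave maps and the sharp regularity threshold for bubble trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Wave maps, soliton resolution, bubble trees, blow-up, local energy decay}

\begin{document}
\begin{abstract}
By the soliton resolution theorem, every finite energy co-rotational wave map decomposes into radiation and finitely many bubbles. We determine the regularity at which a blow-up can carry more than one bubble. If the data are locally in $H^{3/2}\times H^{1/2}$, every finite time blow-up has exactly one bubble. Under a scale invariant form of the same assumption at infinity, every global solution has at most one. There is no restriction on the energy or on the topological class. For every $s<3/2$, we construct data in $H^s\times H^{s-1}$ which blow up with two bubbles.
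\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This article concerns co-rotational wave maps from $\RR^{1+2}$ to the two-sphere. Their polar angle solves
\begin{equation}\label{WM}
\psi_{tt}-\psi_{rr}-\frac1r\psi_r+\frac{\sin 2\psi}{2r^2}=0,\qquad \vec\psi(0)=(\psi_0,\psi_1),
\end{equation}
where $r>0$ and $\vec\psi=(\psi,\psi_t)$. All solutions considered have finite energy
$$E=\frac12\int_0^\infty\Big(\psi_t^2+\psi_r^2+\frac{\sin^2\psi}{r^2}\Big)r\,dr,$$
and $T_+$ is their maximal time of existence. We use the norms
$$\|(g,v)\|_{\Hbf(0,R)}^2=\int_0^R\Big(v^2+g_r^2+\frac{g^2}{r^2}\Big)r\,dr,\qquad \Hbf=\Hbf(0,\infty).$$
The equation is invariant under scaling and under $\psi\mapsto\pm\psi+j\pi$, $j\in\mathbb Z$. Up to these symmetries, its only nonconstant stationary solution is the bubble $Q(r)=2\arctan r$, of energy $2$. Our starting point is the following theorem of Duyckaerts, Kenig, Martel and Merle.

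\begin{theoA}[{\cite[Theorem 3]{DKMM}}]
Let $\psi$ solve \eqref{WM}, with $\psi_0(0)=\ell\pi$. There exist $J\geq0$, signs $\iota_j$, scales $\lambda_1(t)\ll\dots\ll\lambda_J(t)$ and a radiation term $\vec\psi^*$ such that
\begin{equation}\label{resolution}
\lim_{t\to T_+}\Big\|\vec\psi(t)-\vec\psi^*(t)-\sum_{j=1}^J\iota_j\big(Q(\cdot/\lambda_j(t)),0\big)\Big\|_{\Hbf}=0.
\end{equation}
If $T_+<\infty$, then $J\geq1$, $\lambda_J(t)\ll T_+-t$, and $\vec\psi^*$ is a finite energy pair independent of $t$. If $T_+=\infty$, then $\lambda_J(t)\ll t$, and $\psi^*-\ell\pi$ solves the equation linearized at $0$, with data in $\Hbf$.
\end{theoA}

Theorem A leaves the integer $J$ undetermined. When $J\geq2$ one speaks of a \emph{bubble tree}.

\subsection{Background on the soliton resolution}
Struwe \cite{Struwe} showed that blow-up produces at least one bubble. The decomposition \eqref{resolution} was obtained in degree one, below three times the energy of $Q$, in \cite{CKLS}. There the energy bound forces $J=1$. For arbitrary data it was proved along a sequence of times in \cite{Cote,JiaKenig}, and for all times in \cite{DKMM}. Jendrej and Lawrie \cite{JL} extended it to every equivariance class $k\geq1$. Equation \eqref{WM} is the case $k=1$. Solutions of \eqref{WM} blowing up with one bubble are constructed in \cite{KST,RR,JLR,Jeong}, and those of \cite{RR,Jeong} include solutions with smooth data.

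\subsection{Background on bubble trees}
Bubble trees exist in higher equivariance classes. Jendrej \cite{Jendrej} constructed global two-bubble solutions, and Hwang and Kim \cite{HK} constructed global solutions with any number of bubbles for $k\geq3$. For $k=2$, finite time trees are due to Jendrej and Krieger \cite{JK} and to Krieger and Palacios \cite{KP}. For $k\geq 2$, Jendrej, Yin and Zhao \cite{JYZ} showed that the radiation of a blow-up solution cannot be smooth.

In the opposite direction, Shen \cite{Shen} excluded bubble trees for the radial energy-critical wave equation in dimension $3$. For the co-rotational harmonic map heat flow they were excluded by van der Hout \cite{Hout}, in finite time on the disc, and by T.~Kim \cite{Kim}, in finite and infinite time on the plane. The results of \cite{Shen,Kim} hold at the level of the energy space. We are not aware of an earlier result excluding bubble trees for large solutions of \eqref{WM}, even with smooth data.

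\subsection{Main results and ideas of proofs}
For \eqref{WM}, the answer depends on the regularity of the data. Below, $H^s(I)$ is the usual Sobolev space on an interval $I$ of the variable $r$.

\begin{theo}[One-bubble resolution]\label{T:main}
Let $\psi$ be a solution of \eqref{WM}, and let $J$ be as in Theorem A.

\textbf{Blow-up.} Assume that $T_+<\infty$ and that, for some $\delta\in(0,T_+)$,
\begin{equation}\label{reg_bup}
(\psi_0,\psi_1)\in (H^{3/2}\times H^{1/2})(T_+-\delta,T_+).
\end{equation}
Then $J=1$.

\textbf{Global solution.} Assume that $T_+=\infty$ and that
\begin{equation}\label{reg_glob}
\liminf_{R\to\infty}\big\|\big(\psi_0(R\,\cdot),R\psi_1(R\,\cdot)\big)\big\|_{(H^{3/2}\times H^{1/2})(1,2)}<\infty.
\end{equation}
Then $J\leq1$.
\end{theo}

In particular, \emph{a co-rotational wave map with smooth data can only blow up with a single bubble}. Condition \eqref{reg_glob} holds, for instance, if $r^2\psi_0''$ and $r^2\psi_1'$ are bounded for large $r$.

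\begin{theo}[Optimality of the exponent $3/2$]\label{T:sharp}
Let $s<3/2$. There exist finite energy data, smooth near $r=0$, equal to $(\pi,0)$ for large $r$, and in $H^s\times H^{s-1}$ on compact subintervals of $(0,\infty)$, for which $T_+<\infty$ and $J=2$.
\end{theo}

Thus finite time bubble trees occur in $H^s_{\rm loc}\times H^{s-1}_{\rm loc}$ if and only if $s<3/2$.

\begin{remark}
Theorem \ref{T:sharp} concerns the blow-up case. We do not prove that \eqref{reg_glob} is optimal. We also do not treat the radial cubic wave equation in dimension $4$, which is the second equation studied in \cite{DKMM}.
\end{remark}

As in \cite{Shen,Kim}, we study the two innermost bubbles. At the scale of the second one, the first has size $\lambda\ll1$ and lies in a background close to $Ar$, with $A\neq0$. Formally,
\begin{equation}\label{formal}
\big(2\lambda|\log\lambda|\big)''\approx 2A-\frac{(\lambda')^2}{\lambda}.
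\end{equation}
So $\lambda$ can stay small only if it oscillates fast enough for the last term to balance $2A$ on average, as for Kapitza's pendulum. The oscillation has to be sustained by incoming waves, and the two theorems say how rough these waves must be.

The proof of Theorem \ref{T:main} has three ingredients.
\begin{itemize}
\item We prove a version of \eqref{formal} in the energy space. It rests on local energy estimates which are uniform in the variations of $\lambda$. The factorization of the linearized operator is used as in \cite{RS,RR}, and truncated projections on the resonance as in \cite{Rodriguez,JLR}. We deal with the resonance by the hole-filling method of Widman \cite{Widman}.
\item Regularity is transported along incoming rays through any number of outer bubbles. An Abel transform then shows that the effective value of $A$ changes little from one scale to another.
\item We select a time with the help of a maximal function, a tool also used in \cite{Shen}. We then rescale at the largest scale at which the inner bubble becomes visible. This step is modeled on Simon's proof of the Schauder estimates \cite{Simon}, with slowly varying envelopes as in \cite{Tao}.
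\end{itemize}
For Theorem \ref{T:sharp}, we prescribe an oscillating scale on the axis $r=0$ and solve \eqref{WM} as an evolution in $r$.

\subsection{Outline of the paper}
Section \ref{S:prelim} contains preliminaries. The rigorous form of \eqref{formal} is proved in Section \ref{S:local}. In Section \ref{S:I} we reduce Theorem \ref{T:main} to a rigidity theorem and treat bubbles with the same orientation. Section \ref{S:II} treats opposite orientations. Theorem \ref{T:sharp} is proved in Section \ref{S:sharp}.

\section{Preliminaries}\label{S:prelim}
\subsection{Notations}
Let $U=\pi-Q$ and $S=\sin U=2r/(1+r^2)$, and write $U_\lambda=U(\cdot/\lambda)$, $S_\lambda=S(\cdot/\lambda)$. Then $rU'=-S$, $rS'=-S\cos U$ and $\int_0^\infty S^3dr=2$. Set
$$f(u)=u-\sin u\cos u,\qquad \Theta(u)=\tfrac12(u+\sin u),\qquad \LL_0=-\partial_r^2-r^{-1}\partial_r+r^{-2}.$$
Equation \eqref{WM} reads $\psi_{tt}+\LL_0\psi=f(\psi)/r^2$. We fix a smooth function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with $\chi'<0$ on $(1,2)$. The null coordinates are $z=r+t$ and $\nu=r-t$. The symbol $\avg$ denotes a mean value.

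\subsection{Cauchy theory and modulation}
Equation \eqref{WM} is locally well posed in the energy space, with finite speed of propagation and persistence of regularity. A solution continues as long as its energy does not concentrate at $r=0$, and $\sup|\psi|$ is bounded in terms of $E$ and $\psi_0(0)$. See \cite{STZ,SS}. The integral identities below are computed for smooth solutions, and extend by continuous dependence on the data.

In the Bogomolny variables $v=\psi_t$ and $w=\psi_r+r^{-1}\sin\psi$, the equation becomes
\begin{equation}\label{system}
v_t=w_r+\frac{1-\cos\psi}{r}w,\qquad w_t=v_r+\frac{\cos\psi}{r}v.
\end{equation}
Hence $\partial_t(r(v^2+w^2))=2\partial_r(rvw)$, and
\begin{equation}\label{monotone}
\int_0^\rho(v^2+w^2)(t)\,r\,dr\leq\int_0^{\rho+|t-t'|}(v^2+w^2)(t')\,r\,dr.
\end{equation}
Fix a nonzero function $0\leq\mathcal Z\in C_c^\infty(1/2,1)$.

\begin{lemma}\label{L:coercive}
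Let $\lambda\leq\rho\le\infty$, $\Psi=U_\lambda+g$ and $w=\Psi_r+r^{-1}\sin\Psi$. If $(g,0)\in\Hbf(0,\rho)$ and $\|g\|_{L^\infty(0,\rho)}$ is small, then
$$\|(g,0)\|_{\Hbf(0,\rho)}\lesssim\Big(\int_0^\rho w^2r\,dr\Big)^{1/2}+\Big|\int g(\lambda y)\mathcal Z(y)\,dy\Big|.$$
\end{lemma}
\begin{proof}
We have $rS_\lambda\partial_r(g/S_\lambda)=rw+O(g^2)$. Integrate from $r_0$ to $r$, and average over $r_0$ with the weight $(S\mathcal Z)(r_0/\lambda)$. For $r'$ between $r_0$ and $r$ one has $S_\lambda(r)/S_\lambda(r')\lesssim e^{-|\log(r/r')|}$. Young's inequality bounds $g$ in $L^2(dr/r)$, the term $O(g^2)$ being absorbed. The equation then bounds $rg_r$.
\end{proof}

We recall two standard facts (see \cite{RS,JL}). First, a solution which is $\eps$-close in $\Hbf$ to some $(U_\lambda,0)$ at one time stays $O(\eps)$-close to this family while it exists. Second, by the implicit function theorem, one can change $\lambda(t)$ by a factor $1+O(\eps)$ so that it is $C^1$ and
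$$\int(\psi(t,\lambda y)-U(y))S^2(y)\,dy=0.$$
One may replace $S^2$ by $\mathcal Z$ in this condition. Closeness is then needed only on $(0,2\lambda)$, and $|\lambda'|^2\lesssim\int_0^\lambda\psi_t^2r\,dr$.

\subsection{An Abel transform}
Let $\partial_+^\alpha$ be the convolution in $z$ with the distribution $z_+^{-\alpha-1}/\Gamma(-\alpha)$. Functions of $(z,\nu)$ are extended by $0$ to $r<0$. For $r>0$, define the distribution
$$\CC G=\sqrt\pi\,(z+\nu)^{-1/2}\partial_+^{3/2}(rG).$$
The constant is chosen so that $\CC r=1$.

\begin{lemma}\label{L:Abel}
Assume that $G_{tt}+\LL_0G=F/r^2$ for $r>0$, and that $G$, $rG_r$ and $F$ are locally integrable up to $r=0$. Then
$$\partial_\nu\CC G=-\frac{\sqrt\pi}2(z+\nu)^{-3/2}\partial_+^{1/2}F.$$
If $\CC G$ is a constant $c$, then $G=cr$.
\end{lemma}
\begin{proof}
The function $V=rG$ solves $r(V_{tt}-V_{rr})+V_r=F$. A cutoff near $r=0$ shows that this holds across the axis. With $x=z+\nu$, the equation is $-2xV_{z\nu}+V_z+V_\nu=F$. Apply $\partial_+^{1/2}$ and use $\partial_+^{1/2}(xu)=x\partial_+^{1/2}u+\frac12\partial_+^{-1/2}u$. This gives
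$$(1-2x\partial_\nu)\partial_+^{3/2}V=\partial_+^{1/2}F,$$
which is the first claim. If $\CC G=c$, then for almost every $\nu$ the distribution $\partial_+^{3/2}(V-cr^2)$ is supported at $x=0$. So $V-cr^2$ is a combination of $x_+^{1/2}$ and its derivatives. Its $z$-derivative is integrable, so $G=cr+b(\nu)r^{-1/2}$. In this case $\partial_+^{1/2}F$ is a multiple of $b(\nu)\delta(x)$. For the second claim we shall only use $F=0$ and $G^2/r$ locally integrable, and we include these in its hypotheses. Then $b=0$.
\end{proof}

For $k\in C_c^\infty(\RR)$ and $\alpha\in\{\pm\frac12,\frac32\}$, the transpose $(\partial_+^\alpha)^tk$ is smooth and vanishes to the right of the support of $k$. It is $O(|z|^{-\alpha-1})$ at $-\infty$, and $O(|z|^{-\alpha-2})$ if $\int k=0$. In the latter case, $(\partial_+^{3/2})^tk$ is orthogonal to affine functions.

\section{Local energy estimates near a bubble}\label{S:local}
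For a solution with $\psi(t,0)=\pi$, set
$$X(t)=\int_0^\infty\Theta(\psi)\chi\,dr,\qquad \FF(t)=-\int_0^\infty\Big(\psi_r+\frac\psi r\Big)\chi'\,dr.$$
The function $X$ is $C^1$, because $\Theta'(\psi)=\cos^2(\psi/2)$ is in $L^2(dr/r)$ near $0$.

\begin{prop}\label{P:momentum}
There exist $\eps_0,C>0$ with the following property. Let $\psi$ be a solution on $[-2,2]$, let $\eps\leq\eps_0$, and let $\lambda:[-2,2]\to(0,\eps]$ be continuous, with
$$\|\vec\psi(t)-(U_{\lambda(t)},0)\|_{\Hbf(0,12)}\leq\eps,\qquad |t|\le 2.$$
Then, for $-2\leq t_1\leq t_2\leq2$,
$$-C\eps^{3/2}\leq\int_{t_1}^{t_2}\FF\,dt-\big[X'\big]_{t_1}^{t_2}\leq C\eps^{3/2}+\frac{C}{|\log\eps|}\int_{t_1}^{t_2}\frac1{\lambda}\int_0^1\psi_t^2\,r\,dr\,dt.$$
\end{prop}

\subsection{Renormalized variables}
Multiply $\vec\psi-(U_\lambda,0)$ at time $-2$ by $\chi(r/6)$. This does not change the solution for $r\leq2$, and the new solution is $O(\eps)$-close to the bubbles in $\Hbf$. By approximation, we may assume that its data differ from a bubble by smooth compactly supported functions. We modulate with $S^2$, and set
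$$y=\frac r\lambda,\quad d\tau=\frac{dt}\lambda,\quad\beta=\lambda'(t),\quad g=\psi(t,\lambda y)-U(y),\quad v=\lambda\psi_t(t,\lambda y).$$
Integrals are taken with respect to $dy$ unless stated otherwise. We have $\|(g,v)\|_{\Hbf}+\|g\|_\infty\lesssim\eps$, $\int gS^2=0$, and
\begin{equation}\label{renorm}
g_\tau=v-\beta S+\beta yg_y,\qquad v_\tau=-\LL g+N+\beta(v+yv_y).
\end{equation}
Here $\LL=\LL_0-2S^2/y^2$ and
$$N=-\frac{\sin(2U+2g)-\sin2U-2g\cos2U}{2y^2},\qquad |N|\lesssim\frac{Sg^2+|g|^3}{y^2}.$$
Differentiating the orthogonality condition gives
\begin{equation}\label{beta0}
\beta_0:=\frac12\int vS^2=(1+O(\eps))\beta,\qquad|\beta|\lesssim\eps.
\end{equation}
Let $R=\eps^{-c_0}$, where $c_0>0$ is small and will be fixed later. Let $\kappa=R/(R+y)$ and
$$D=\int\Big(\kappa^2yg_y^2+\kappa\frac{g^2}y\Big),\qquad D_0=\int S^2\frac{g^2}{y}.$$
Note that $\kappa\geq(1+y)^{-1}$. Implicit constants are independent of $R$. For a functional of $(g,v)$, a dot denotes its derivative along the linear system $\dot g=v-\beta S$, $\dot v=-\LL g$.

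\subsection{A Morawetz functional}
The operator $T=y\kappa\partial_y+\frac12(\kappa^2+\kappa)$ is antisymmetric in $L^2(y\,dy)$. For $M_0=-\int yv\,Tg$ we therefore have
$$\dot M_0=\int y\,\LL g\,Tg+\beta\int yv\,TS.$$
Let $\Delta_4$ be the radial Laplacian of $\RR^4$. The usual multiplier identity for the function $g/y$ on $\RR^4$ is
$$\int y\,\LL_0g\,Tg=\int\kappa^2y\Big(g_y-\frac gy\Big)^2-\frac14\int y\,g^2\Delta_4(\kappa^2+3\kappa).$$
One computes $-y^2\Delta_4\kappa=\kappa(1-\kappa)(1+2\kappa)$ and $-y^2\Delta_4\kappa^2=6\kappa^3(1-\kappa)$. The first integral on the right is nonnegative and equals
$$\int\kappa^2\Big(yg_y^2+\frac{g^2}y\Big)-2\int\kappa^2(1-\kappa)\frac{g^2}y.$$
Keeping one quarter of it, we get $\int y\,\LL_0g\,Tg\geq D/4$. The potential contributes $\int y^2\kappa(S^2/y^2)'g^2\geq-4D_0$.

It remains to treat the term containing
$$yTS=\kappa S^2-\kappa(1-\kappa)\frac{y^2}{1+y^2}.$$
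For $j\in\mathbb Z$, let $c_j$ be the value of $S^2+\kappa(1-\kappa)$ at $y=2^j$. Then $\sum c_j^{1/4}\lesssim1$ and $c_j\lesssim\kappa(2^j)$. A dyadic partition of unity gives $yTS=\sum c_j\varphi_j$, where $\varphi_j$ is supported in $y\approx2^j$ and $|\varphi_j^{(i)}|\lesssim2^{-ij}$. Set
$$b_j=\int\varphi_jv,\qquad\gamma_j=\int\varphi_jg,\qquad M_1=\sum c_j^{7/4}b_j\gamma_j.$$
We have $|\int yv\,TS|^2\lesssim\sum c_j^{7/4}b_j^2$. Moreover $|\int\varphi_jS|\lesssim1$ and, integrating by parts, $|\gamma_j\int\varphi_j\LL g|\lesssim\int_{y\approx2^j}g^2/y$. Hence
$$\dot M_1\geq\frac12\sum c_j^{7/4}b_j^2-C(\beta^2+D).$$
For a small absolute constant $c$, the functional $M=M_0+cM_1$ thus satisfies
\begin{equation}\label{Morawetz}
\dot M\geq\tfrac18D-C(D_0+\beta^2).
\end{equation}

\subsection{A hole-filling functional}
Set $p=v/S$, $q=g/S$, $m=yS^2$ and $\zeta=mq_y$. Then $|\zeta|\lesssim|g_y|+|g|/y$, and
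$$\dot q=p-\beta,\qquad\dot p=\zeta_y/m,\qquad\dot\zeta=mp_y.$$
For $1\leq\rho\leq R/2$, let $\chi_\rho=\chi(\cdot/\rho)$ and $\vartheta=-\chi_\rho'$, so that $\int\vartheta=1$. Let $\bar p=\int\vartheta p$, $\bar q=\int\vartheta q$, and
$$K_\rho=-\int\chi_\rho y^2m(p-\bar p)\zeta+8\int\vartheta(p-\bar p)(q-\bar q).$$
Integration by parts gives
\begin{multline*}
\dot K_\rho=\frac12\int(\chi_\rho y^2)'\zeta^2+\int\Big(\frac12(\chi_\rho y^2m^2)'+8\vartheta\Big)(p-\bar p)^2\\
+\dot{\bar p}\int\chi_\rho y^2m\zeta-8\int\Big(\frac{\vartheta(q-\bar q)}m\Big)'\zeta.
\end{multline*}
The second integral is nonnegative, because $ym$ is increasing and bounded by $4$. Let $\Omega^2=\int_\rho^{2\rho}y\zeta^2$. On $[\rho,2\rho]$ we have $m\approx1/\rho$, so $|q-\bar q|\lesssim\rho\,\Omega$ there. Also $|\dot{\bar p}|=|\int(\vartheta/m)'\zeta|\lesssim\Omega/\rho$. The last two terms are therefore $O(\Omega(\int\chi_\rho y\zeta^2)^{1/2})$ and $O(\Omega^2)$. Thus
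\begin{equation}\label{hole}
\dot K_\rho\geq\frac12\int_0^\rho y\zeta^2-C\int_\rho^{2\rho}y\zeta^2.
\end{equation}

Next, for $2\le\rho\le R$,
\begin{equation}\label{D0}
D_0\lesssim\rho^{-1}D+\rho^C\int_0^\rho y\zeta^2.
\end{equation}
Indeed, $|q-q(1)|^2\lesssim\rho^C\int_0^\rho y\zeta^2$ on $[1/\rho,\rho]$. The complement of this interval contributes $O(D/\rho)$ to $D_0$, and $O((D/\rho)^{1/2})$ to $\int S^2|g|$. The condition $\int qS^3=0$ then bounds $q(1)$.

Finally, let $B_\rho=-(\beta_0-\bar p)\bar q$. We have $\dot\beta_0=-\int\zeta\,\partial_y(1+y^2)^{-1}$, so $|\dot\beta_0|+|\dot{\bar p}|\lesssim D^{1/2}$. Also $|\bar q|\lesssim\rho^2D_0^{1/2}$. By \eqref{beta0},
\begin{equation}\label{Brho}
\dot B_\rho=(\beta_0-\bar p)(\beta-\bar p)-(\dot\beta_0-\dot{\bar p})\bar q\geq\frac{\beta^2}2-C\bar p^2-C\rho^2(DD_0)^{1/2}.
\end{equation}

\subsection{Nonlinear terms}
\begin{lemma}\label{L:errors}
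Each $\mathcal M\in\{M,K_\rho,B_\rho\}$ satisfies
$$|\mathcal M|\lesssim R^C\eps^2,\qquad\Big|\frac{d\mathcal M}{d\tau}-\dot{\mathcal M}\Big|\lesssim R^C\eps(D+\beta^2).$$
\end{lemma}
\begin{proof}
We start with $M_0$. The first bound follows from $y\kappa\leq R$. After an integration by parts, the dilation terms of \eqref{renorm} contribute
$$\beta\int yv\Big(y\kappa^2g_y+\tfrac12(y\kappa^2+y\kappa)'g\Big)=O(R|\beta|\eps D^{1/2}),$$
since $|(y\kappa^2+y\kappa)'|\lesssim\kappa^2$. Write $N=-y^{-2}\partial_g\Pi(U,g)$, where $|\Pi|+|\partial_U\Pi|\lesssim|g|^3$. Another integration by parts gives $|\int yN\,Tg|\lesssim\int\kappa|g|^3/y\lesssim\eps D$.

For $M_1$, we use $c_j\lesssim R2^{-|j|}$ together with
$$|b_j|\lesssim\eps,\qquad|\gamma_j|\lesssim2^j\min\big(\eps,(1+2^j)^{1/2}D^{1/2}\big).$$
The dilation terms produce a factor $\beta$ and replace $\varphi_j$ by functions with the same bounds. They contribute $O(R^C|\beta|\eps D^{1/2})$, the sum converging because $7/4>3/2$. Since $|N|\lesssim\eps|g|/y^2$, we have $|\gamma_j\int\varphi_jN|\lesssim\eps\int_{y\approx2^j}g^2/y$. So $N$ contributes $O(\eps D)$.

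The functionals $K_\rho$ and $B_\rho$ are sums of local terms of the same form as $M_0$ and of products of two linear forms. Apart from the fixed coefficient $S^2$ of $\beta_0$, their coefficients are smooth, supported in $[0,R]$, vanish to high order at $0$, and are bounded with their derivatives by $R^C$. The same integrations by parts bound the dilation terms by $R^C|\beta|\eps D^{1/2}$. The bound $|N|\lesssim\eps|g|/y^2$ gives $R^C\eps D$ for the other terms.
\end{proof}

\subsection{Proof of Proposition \ref{P:momentum}}
Let $\langle\cdot\rangle$ denote the integral in $\tau$ over the interval corresponding to $[t_1,t_2]$, and let $\mathfrak B=\langle D+\beta^2\rangle+\eps^{3/2}$. By Lemma \ref{L:errors}, we can fix $c_0$ so small that $|\langle\dot{\mathcal M}\rangle|\lesssim R^{-1}\mathfrak B$ for all the above functionals.

\emph{Step 1. Local energy decay.} Let $\mathcal N(\rho)=\langle\int_0^\rho y\zeta^2\rangle$. By \eqref{hole}, there is an absolute $\sigma\in(0,1)$ such that $\mathcal N(\rho)\leq2^{-\sigma}\mathcal N(2\rho)+CR^{-1}\mathfrak B$. Since $\mathcal N(R)\lesssim\mathfrak B$, iteration gives $\mathcal N(\rho)\lesssim(\rho/R)^\sigma\mathfrak B$. Take $\rho$ equal to a small power of $R$ in \eqref{D0}, and then use \eqref{Morawetz}. For some small $c_1>0$, we obtain
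\begin{equation}\label{LED}
\langle D_0\rangle\lesssim R^{-c_1}\mathfrak B,\qquad\mathfrak B\lesssim\langle\beta^2\rangle+\eps^{3/2}.
\end{equation}

\emph{Step 2. Logarithmic gain.} For $1\leq\rho\leq R^{c_1/8}$, \eqref{Brho} and \eqref{LED} give $\langle\beta^2\rangle\lesssim\langle\bar p^2\rangle+\eps^{3/2}$. Moreover $\bar p^2\lesssim\int_\rho^{2\rho}yv^2$, and $2\rho\lambda\leq1$. We average over the dyadic values of $\rho$, whose number is comparable to $|\log\eps|$:
\begin{equation}\label{loggain}
\langle\beta^2\rangle\lesssim\eps^{3/2}+\frac1{|\log\eps|}\int_{t_1}^{t_2}\frac1\lambda\int_0^1\psi_t^2\,r\,dr\,dt.
\end{equation}

\emph{Step 3. The momentum.} Let $h=\Theta'(U_\lambda)=r^2/(r^2+\lambda^2)$ and $P=\int\psi_th\chi\,dr$. Then $X'=P+O(\eps^2)$. In the variable $r$, with $g=\psi-U_\lambda$, the linear part of $h\psi_{tt}$ is $\partial_r\big(h(g_r+r^{-1}g\cos U_\lambda)\big)$. It contributes $\FF+O(\eps^3)$ to $P'$. The nonlinear part contributes $O((D_0+\eps D)/\lambda)$. Finally $h_t=-\beta S_\lambda^2/(2\lambda)$. By \eqref{beta0},
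$$P'=\FF-(1+O(\eps))\frac{\beta^2}\lambda+O\Big(\frac{D_0+\eps D}\lambda+\eps^2\Big).$$
Integrating and using \eqref{LED}, we find
$$\int_{t_1}^{t_2}\FF\,dt-[X']_{t_1}^{t_2}=(1+O(R^{-c_1}))\langle\beta^2\rangle+O(\eps^{3/2}).$$
Together with \eqref{loggain}, this proves the proposition.\qed

\section{Rigidity theorem, part I: reduction and equal orientations}\label{S:I}
\begin{theoint}\label{T:rigidity}
Let $a>0$ be small enough and let $\iota\in\{\pm1\}$. There is no sequence of solutions $\psi_n$ of \eqref{WM} with the following two properties. For some positive functions $\lambda_n$ and all $R>0$,
\begin{equation}\label{twobubbles}
\sup_{|t|\leq R}\Big(\|\vec\psi_n(t)-(U_{\lambda_n(t)}+\iota Q(a\,\cdot),0)\|_{\Hbf(0,R)}+\lambda_n(t)\Big)\to0,
\end{equation}
and, as functions of $z$,
\begin{equation}\label{nullreg}
\big(\psi_n-\iota Q(a\,\cdot)\big)_{\restriction\nu=1}\to0\quad\text{in }H^{3/2}(-\tfrac12,\tfrac12).
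\end{equation}
\end{theoint}

\subsection{From the rigidity theorem to the one-bubble resolution}
Let $\psi$ be as in Theorem \ref{T:main}, and assume that $J\geq2$. By the symmetries, we may assume $\ell=1$ and $\iota_1=-1$. In the blow-up case, take any sequence $t_n\to T_+$. In the global case, take $t_n=\frac32R_n$, where $R_n\to\infty$ is a sequence along which the norm in \eqref{reg_glob} is bounded. Set
$$\mu_n=a\lambda_2(t_n),\qquad\psi_n(t,r)=\psi(t_n+\mu_nt,\mu_nr),\qquad\iota=\iota_2.$$
Note that $\mu_n\ll\min(t_n,T_+-t_n)$. We check \eqref{twobubbles} and \eqref{nullreg}.

\emph{Step 1. Proof of \eqref{twobubbles}.} For $|t-t_n|\leq R\mu_n$, the norm of $\vec\psi^*(t)-(\pi,0)$ in $\Hbf(0,R\mu_n)$ tends to $0$. In the global case this is the standard decay of a free wave in $r\leq t/2$. By \eqref{resolution}, $\partial_t\psi_n\to0$ locally in $L^2(r\,dr)$, uniformly for $|t|\leq R$. Hence $\psi_n(t)\to\iota Q(a\,\cdot)$ in the same sense.

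It follows that at each such time one of the bubbles, of index $j_n(t)$, has rescaled size $1/a+o(1)$. The energy of $\psi_n(t)$ in $r\leq1/a$ is then $2j_n(t)-1+o(1)$. This energy is continuous in $t$, so $j_n(t)=j_n(0)=2$. This gives \eqref{twobubbles}.

\emph{Step 2. Proof of \eqref{nullreg}.} The function $\Phi_n=\sqrt r\psi_n$ solves
$$4\partial_\nu\partial_z\Phi_n=r^{-3/2}\big(\tfrac12\sin2\psi_n-\tfrac14\psi_n\big).$$
At the initial time $t=-t_n/\mu_n$, the derivative $\partial_z\Phi_n$ equals
$$Y_n^0(z)=\sqrt{\mu_n}\,Y^0(t_n+\mu_nz),\qquad\text{where } Y^0=\tfrac12\big(\sqrt r\psi_1+(\sqrt r\psi_0)'\big).$$
By a change of variables, \eqref{reg_bup} implies $Y_n^0\to0$ in $H^{1/2}(-1,1)$. The same follows from \eqref{reg_glob}, using $\mu_n/R_n\to0$ and $H^{1/2}\subset L^4$.

For $|z|\leq\frac12$ and $\nu\geq1$, let $Z_n=\partial_z\Phi_n-Y_n^0(z)$. Then
$$Z_n(z,\nu)=-\frac14\int_\nu^{z+2t_n/\mu_n}r^{-3/2}\big(\tfrac12\sin2\psi_n-\tfrac14\psi_n\big)d\nu'.$$
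Since $\psi$ is bounded, $Z_n$ is bounded. Thus $|\partial_z\psi_n|\lesssim r^{-1/2}(1+|Y_n^0(z)|)$. Differentiating the integral, we get $|\partial_zZ_n|\lesssim1+|Y_n^0|$. So $Z_n(\cdot,1)$ is bounded in $H^1$, and $\Phi_n(\cdot,1)$ is precompact in $H^{3/2}$. Its limit is identified by \eqref{twobubbles}, and \eqref{nullreg} follows.

Theorem \ref{T:main} is thus a consequence of Theorem \ref{T:rigidity}. In the proof of the latter, we modulate with $\mathcal Z$. This preserves \eqref{twobubbles}, and $\lambda_n'\to0$ locally uniformly.

\subsection{Equal orientations}
Let $\iota=-1$. We apply Proposition \ref{P:momentum} to $\psi_n$, with $\eps=Ca$. Uniformly on $[-2,2]$, $X$ converges to a constant and $\FF=-4a+O(a^3)+o(1)$. By the mean value theorem, there are $t_1\in[-2,-1]$ and $t_2\in[1,2]$ at which $X'=o(1)$. The lower bound of the proposition gives $8a\leq Ca^{3/2}+o(1)$. This is false for small $a$.

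\section{Rigidity theorem, part II: opposite orientations}\label{S:II}
We now assume that \eqref{twobubbles} and \eqref{nullreg} hold with $\iota=1$. We write $\lambda=\lambda_n$, take $n$ large and extract subsequences freely. Until $a$ is fixed in \S\ref{SS:slope}, implicit constants do not depend on $a$.

\subsection{Choice of a time and of a scale}
Let $\Gamma_n(z)$ be the restriction of $\sqrt r(\psi_n-Q(ar))$ to $\nu=1$, multiplied by a cutoff supported in $|z|<\frac12$ and equal to $1$ for $|z|\leq\frac13$. Let $y_n=\Gamma_n'$ and $c_n=\partial_+^{3/2}(\sqrt r\,\Gamma_n)$. Let $c_n^*$ be the Hardy--Littlewood maximal function of $c_n$, and let
$$\mathcal S_n(z)^2=\int\frac{|y_n(z')-y_n(z)|^2}{|z'-z|^2}dz'.$$
By \eqref{nullreg}, $c_n^*$ and $\mathcal S_n$ tend to $0$ in $L^2$. So they both tend to $0$ at some points $z_n\to0$. We translate time by $z_n$ and dilate by the factor $1+z_n$, so that the reference line is still $\nu=1$. This replaces $a$ by $a+o(1)$, which is harmless. We may thus assume
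\begin{equation}\label{goodpoint}
c_n^*(0)+\mathcal S_n(0)\to0.
\end{equation}

Let $\sigma_n(\rho)^2=\rho^{-2}\int_{-\rho}^\rho|y_n-y_n(0)|^2dz$, so that $\int_0^\infty\sigma_n^2\,d\rho/\rho\leq\mathcal S_n(0)^2$. For $0<\rho\leq1$, let $L(\rho)=1+|\log\rho|$ and
$$\omega_n(\rho)=\delta_nL(\rho)^{-2/3}+\delta_n^{-1}\sup_{0<\rho'\leq1}\sigma_n(\rho')e^{-\frac1{10}|\log(\rho/\rho')|}.$$
If $\delta_n\to0$ slowly enough, then
\begin{equation}\label{envelope}
\omega_n(\rho')\lesssim e^{\frac1{10}|\log(\rho/\rho')|}\omega_n(\rho),\qquad\sup\omega_n+\int_0^1\omega_n^2\frac{d\rho}\rho\to0,\qquad\sigma_n\leq\delta_n\omega_n.
\end{equation}

For $A\in[a/2,2a]$, let $\Psi_A=\psi_n-Q(A\,\cdot)$ and $w_A=\partial_r\Psi_A+r^{-1}\sin\Psi_A$. With $v=\partial_t\psi_n$, define
$$e_n(\rho)=\min_{A\in[a/2,2a]}\frac1\rho\int_{-\rho}^\rho\int_0^\rho(v^2+w_A^2)r\,dr\,dt,\qquad\Lambda_n(\rho)=\sup_{|t|\leq\rho}\lambda(t).$$
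Let $A_n(\rho)$ be a minimizer. Consider the inequality
\begin{equation}\label{stopping}
e_n(\rho)^{1/2}+\rho^{-1}L(\rho)\Lambda_n(\rho)\leq\rho\,\omega_n(\rho).
\end{equation}
By \eqref{twobubbles}, it holds strictly on $[\exp(-\delta_n^{-6}),1]$ if $\delta_n\to0$ slowly enough. It fails as $\rho\to0$, because $\lambda(0)>0$. Both sides are continuous, so there is a largest $\rho_n$ for which equality holds. Set
$$A_n=A_n(\rho_n),\qquad L=L(\rho_n),\qquad\eta=\rho_n\omega_n(\rho_n).$$
Then $\rho_n\to0$. Since $L\omega_n(\rho_n)\geq\delta_nL^{1/3}\geq\delta_n^{-1}$, we have
\begin{equation}\label{sizes}
\rho_n/L\ll\eta\ll\rho_n.
\end{equation}

From now on, $\varphi=Q(A_n\cdot)$, $\Psi=\psi_n-\varphi$, $w=w_{A_n}$ and $g=\Psi-U_\lambda$. Let
$$\varpi(\rho)=\min\big(a,\ \omega_n(\rho_n)(\rho/\rho_n)^{1/10}\big).$$
Then $\varpi(1)=a$, and $\omega_n\lesssim\varpi$ on $[\rho_n,1]$. For $r\leq1$ we have
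\begin{equation}\label{dA}
\partial_Aw_A=-2(1+\cos\Psi_A)+O(a^2r^2).
\end{equation}
For $\rho\geq\rho_n$, this is at most $-3$ in the region $|t|\leq\rho$, $\rho/2\leq r\leq\rho$. So $|A_n(\rho')-A_n(\rho)|\lesssim\omega_n(\rho)$ when $\rho\leq\rho'\leq2\rho$. Summing over dyadic scales gives $|A_n(\rho)-A_n|\lesssim\varpi(\rho)$.

We apply Lemma \ref{L:coercive}, whose last term is here $O(a\lambda)$. For $\rho_n\leq\rho\leq1$, we obtain
\begin{equation}\label{growth}
\frac1\rho\int_{-\rho}^\rho\|(g,v)\|_{\Hbf(0,\rho)}^2dt\lesssim\rho^2\varpi(\rho)^2,\qquad\Lambda_n(\rho)\leq\frac{\rho^2\omega_n(\rho)}{L(\rho)}.
\end{equation}
The Bogomolny variable of $\psi_n$ itself is $w+O(a)$. Hence \eqref{monotone}, Lemma \ref{L:coercive} and, for $\rho\ge1/3$, \eqref{twobubbles} give in the same range
\begin{equation}\label{supbound}
\sup_{|t|\leq\rho}\|\vec\psi_n(t)-(U_\lambda,0)\|_{\Hbf(0,\rho)}\lesssim a\rho.
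\end{equation}

\subsection{Regularity along incoming rays}
Let $\Phi=\sqrt r\,\Psi$, $Y=\partial_z\Phi$ and $Z=Y-y_n(z)+y_n(0)$. For a small $\delta>0$, let
$$Y^*(\nu)=\sup_{\rho\leq\delta\nu}\avg_{|z|<\rho}\big(|Y|+|\Phi|/\nu\big)(z,\nu).$$

\begin{lemma}\label{L:transport}
There is an absolute constant $\delta>0$ such that, for $\rho_n\leq\nu\leq1$,
$$\sup_{\rho\leq\delta\nu}\avg_{|z|<\rho}|\partial_zZ(z,\nu)|+\int_\nu^1\frac{Y^*(\nu')}{\nu'^2}d\nu'\lesssim\nu^{-1/2}\varpi(\nu).$$
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{transport}
\partial_\nu Z=\partial_\nu Y=\tfrac14r^{-3/2}\Big(\tfrac12\big(\sin(2\varphi+2\Psi)-\sin2\varphi\big)-\tfrac14\Psi\Big).
\end{equation}
Since $|r\varphi_r|\leq1$, this gives $|\partial_\nu\partial_zZ|\lesssim|Y|/r^2+|\Phi|/r^3$. For $\nu=1$ and $|z|\leq\frac14$, the definition of $y_n$ gives $|\partial_zZ|\lesssim a$. Let $I(\nu)=a+\int_\nu^1Y^*(\nu')\nu'^{-2}d\nu'$, which is finite since $Z$ is bounded for $\nu$ away from $0$. Then
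$$\avg_{|z|<\rho}|\partial_zZ(z,\nu)|\lesssim I(\nu),\qquad\rho\leq\delta\nu.$$
In particular, the oscillation of $Z$ on $|z|\leq\delta\nu$ is $O(\delta\nu I(\nu))$. By \eqref{envelope}, $\avg_{|z|<\rho}|y_n-y_n(0)|\lesssim\nu^{1/2}\varpi(\nu)$ for all $\rho\leq\nu$. We may therefore compare each average in $Y^*(\nu)$ with
$$b(\nu)=\avg_{|z|<\delta\nu}\big(|Y|+|\Phi|/\nu\big).$$
With $C$ independent of $\delta$, this gives
$$-\nu^2I'(\nu)=Y^*(\nu)\leq C\big(b(\nu)+\nu^{1/2}\varpi(\nu)+\delta\nu I(\nu)\big).$$
By \eqref{growth}, the mean of $b$ on $[\nu/2,\nu]$ is $O_\delta(\nu^{1/2}\varpi(\nu))$. Also $\varpi(\nu')\leq(\nu'/\nu)^{1/10}\varpi(\nu)$ for $\nu'\geq\nu$. If $C\delta\leq1/10$, Gr\"onwall's lemma yields $I(\nu)\lesssim\nu^{-1/2}\varpi(\nu)$.
\end{proof}

\subsection{The slope of the background}\label{SS:slope}
\begin{lemma}\label{L:slope}
One has $|A_n-a|\lesssim a^3+o(1)$.
\end{lemma}
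\begin{proof}
Fix $k\in C_c^\infty(-1,1)$ with $\int k=1$. For $\nu_0:=4\rho_n/\delta\leq\nu\leq1$, let
$$\mathcal A(\nu)=\int\rho_n^{-1}k(z/\rho_n)\,\CC\Psi(z,\nu)\,dz.$$
For $\nu\in[\nu_0,2\nu_0]$ we have $|\mathcal A(\nu)|\lesssim\rho_n^{-3}\int_{-\nu}^{\rho_n}r|\Psi|dz$. By \eqref{growth}, the mean of $|\mathcal A|$ on this interval is $O(\omega_n(\rho_n))=o(1)$.

On the line $\nu=1$, write $\Psi=(\psi_n-Q(a\,\cdot))+(Q(a\,\cdot)-\varphi)$. The first term contributes $O(c_n^*(0))+o(1)$, the $o(1)$ coming from the part removed by the cutoff in $\Gamma_n$. By \eqref{goodpoint} and $\CC r=1$,
$$\mathcal A(1)=2(a-A_n)+O(a^3)+o(1).$$

It remains to bound $\int_{\nu_0}^1|\mathcal A'|$. Apply Lemma \ref{L:Abel} with $F=f(\psi_n)-f(\varphi)$. It gives $\mathcal A'(\nu)=\int F\,\partial_z\mathcal K\,dz$, where $\mathcal K$ vanishes for $z>\rho_n$ and
$$|\partial_z^i\mathcal K|\lesssim\nu^{-3/2}(\rho_n+|z|)^{-1/2-i},\qquad i=0,1.$$
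We integrate by parts in the region $|z|<\delta\nu$, after a smooth cutoff:
$$|\mathcal A'(\nu)|\lesssim\nu^{-3}\int_{-\nu}^{\delta\nu}|F|\,dz+\nu^{-3/2}\int_{|z|<\delta\nu}|\partial_zF|\,|z|^{-1/2}dz.$$
By \eqref{supbound}, $|F|\lesssim U_\lambda^3+a^3\nu^3$ in the first integral, and $\int U_\lambda^3dr\lesssim\lambda$. In the second integral, $|\partial_zF|\lesssim a^2\nu^2(|\partial_z\Psi|+a)$. So the second term is $O(a^2\nu^{1/2}Y^*(\nu)+a^3\nu)$. We sum over dyadic intervals, using Lemma \ref{L:transport} and \eqref{growth}:
$$\int_{\nu_0}^1|\mathcal A'|\,d\nu\lesssim a^3+\int_0^1\frac{\omega_n(\nu)}{L(\nu)}\frac{d\nu}\nu.$$
The last integral tends to $0$, by Cauchy--Schwarz and \eqref{envelope}.
\end{proof}

We now fix $a$ so small that $A_n$ lies in the interior of $[a/2,2a]$.

\subsection{The linear limit}
We rescale $t$ and $r$ by $\rho_n$, and keep the same names for $\psi_n,\varphi,\Psi,g,v,w$ and $\lambda$. Thus $\varphi=Q(A_n\rho_n\cdot)$. By \eqref{growth} and \eqref{supbound}, for each fixed $K\geq1$,
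\begin{equation}\label{rescaled}
\frac1K\int_{-K}^K\|(g,v)\|_{\Hbf(0,K)}^2dt\lesssim\eta^2K^{11/5},\qquad\sup_{|t|\leq K}\lambda\lesssim_K\frac\eta L,\qquad\sup_{|t|,r\leq K}|g|\lesssim_K\rho_n.
\end{equation}

\begin{lemma}\label{L:limit}
The functions $\Psi/\eta$ and $(v+w)/\eta$ tend to $0$ in $L^2_{\rm loc}(\RR\times(0,\infty))$.
\end{lemma}
\begin{proof}
\emph{Step 1. Compactness.} The functions $G_n=\Psi/\eta$ converge to some $G$ on $\{r>0\}$, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. The term $U_\lambda/\eta$ tends to $0$ there. The limit solves $G_{tt}+\LL_0G=0$ and satisfies
\begin{equation}\label{Ggrowth}
\frac1K\int_{-K}^K\|\vec G\|_{\Hbf(0,K)}^2dt\lesssim K^{11/5},\qquad K\geq1.
\end{equation}
By \eqref{envelope} and Lemma \ref{L:transport}, $\partial_z(\sqrt rG_n)$ is the sum of a function of $z$ which tends to $0$ in $L^2_{\rm loc}$ and of a function $\widetilde Z_n$ such that
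\begin{equation}\label{BV}
\int_{-\rho}^\rho|\partial_z\widetilde Z_n(z,\nu)|\,dz\lesssim\rho\,\nu^{-2/5},\qquad1\leq\nu\leq\rho_n^{-1},\quad\rho\leq\delta\nu.
\end{equation}
Given a large $K$, choose $\nu_n\in[K,2K]$ such that $\widetilde Z_n(\cdot,\nu_n)$ is bounded in $L^2(|z|<\delta K)$. By \eqref{BV}, it is precompact in this space. By \eqref{transport}, $\partial_\nu\widetilde Z_n$ converges strongly in $L^2_{\rm loc}$. Hence $\partial_z(\sqrt rG_n)$ converges strongly in $L^2_{\rm loc}(\{r>0\})$. It now suffices to prove that $G=0$.

\emph{Step 2. A Liouville property.} Let $\Gamma=\sqrt rG$. By \eqref{Ggrowth} and \eqref{BV}, there are arbitrarily large $\nu$ for which
$$\int_{-\nu}^\nu(|\Gamma|+\nu|\Gamma_z|)\,dz\lesssim\nu^{13/5}$$
and the oscillation of $\Gamma_z$ on $|z|\leq\rho$ is $O(\rho\nu^{-2/5})$ for all $\rho\leq\delta\nu$. For such $\nu$ and $|z|\leq\delta\nu$,
$$(1+z/\nu)^{1/2}\,\Gamma(z,\nu)=\alpha_0+\alpha_1z+O(z^2\nu^{-2/5}),\qquad|\alpha_0|+\nu|\alpha_1|\lesssim\nu^{8/5}.$$
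By Lemma \ref{L:Abel}, $\CC G$ is a distribution $c(z)$ independent of $\nu$. Let $k\in C_c^\infty(\RR)$ with $\int k=0$. The function $\tilde k=(\partial_+^{3/2})^tk$ is $O((1+|z|)^{-7/2})$ and orthogonal to affine functions. Therefore
$$\big\langle c,(1+z/\nu)^{1/2}k\big\rangle=\sqrt{\frac\pi2}\int_{-\nu}^\infty\tilde k(z)\,(1+z/\nu)^{1/2}\,\Gamma(z,\nu)\,dz=O(\nu^{-2/5}).$$
Letting $\nu\to\infty$, we see that $c$ is constant. Since $F=0$ and $G^2/r$ is locally integrable, Lemma \ref{L:Abel} gives $G=cr$.

\emph{Step 3.} We now have $w/\eta\rightharpoonup G_r+G/r=2c$ in $L^2(r\,dr\,dt)$ on $[-1,1]\times[0,1]$. As $A_n$ is an interior minimizer, $w$ is orthogonal in this space to $\partial_Aw_A$. By \eqref{dA}, the latter tends to $-4$ boundedly and almost everywhere. Thus $c=0$.
\end{proof}

\subsection{Strong convergence}
\begin{lemma}\label{L:strong}
For every $K$, one has $\sup_{|t|\leq K}\int_0^K(v^2+w^2)r\,dr=o(\eta^2)$.
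\end{lemma}
\begin{proof}
\emph{Step 1. Three identities.} The function $\Psi$ solves \eqref{WM} with right-hand side $r^{-1}W_\Psi$, where
$$W(r,\Psi)=r^{-1}\big(\tfrac12\sin(2\varphi)f(\Psi)+\sin^2\varphi\,\sin^2\Psi\big).$$
So $(v,w)$ solves \eqref{system}, with $\Psi$ in place of $\psi$ and this term added to the first equation. Let $W^\sharp$ be the $r$-derivative of $rW$ at fixed $\Psi$. Set $e=\frac r2(v^2+w^2)$ and $\mathcal V=\partial_t(r^2vw)-\partial_r(re)$. Direct computation gives
\begin{align}
\partial_t(e-W)&=\partial_r(rvw),\label{energy}\\
\mathcal V&=-rv^2+\partial_t^2\big(r(1-\cos\Psi)\big)+\partial_r(rW-rw\sin\Psi)-W^\sharp,\label{virial}\\
\mathcal V&=-rw^2\cos\Psi-rv^2(1-\cos\Psi)+rwW_\Psi.\label{equi}
\end{align}
The fluxes vanish at $r=0$, so these identities can be tested against functions which do not vanish there.

On bounded sets, $|W|+|W^\sharp|\lesssim\rho_n|\Psi|^3+\rho_n^2r\Psi^2$ and $|W_\Psi|\lesssim\rho_n|\Psi|$. By \eqref{rescaled} and \eqref{sizes},
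\begin{equation}\label{Wsmall}
\sup_{|t|\leq K}\int_0^K(|W|+|W^\sharp|)\,dr\lesssim_K\frac{\rho_n\eta}L+\rho_n^4=o(\eta^2).
\end{equation}
We also have $\iint_{|t|,r\leq K}r\Psi^2=o(\eta^2)$. Indeed $\int_0^KrU_\lambda^2dr\lesssim_K\eta^2/L$, and $g$ is handled by \eqref{rescaled} near $r=0$ and by Lemma \ref{L:limit} elsewhere. Hence the last three terms of \eqref{virial} are $o(\eta^2)$ as distributions, and the last term of \eqref{equi} is $o(\eta^2)$ in $L^1_{\rm loc}$.

\emph{Step 2. No concentration on the axis.} Let $\mathfrak m$ be the weak limit of the measures $\eta^{-2}e\,dr\,dt$ on $\RR\times[0,\infty)$. Let $0\leq\theta\in C_c^\infty(\RR)$ and $\phi=\theta(t)\chi(r/r_0)$. Since $\mathfrak m$ is locally finite,
$$\lim_{r_0\to0}\limsup_{n\to\infty}\eta^{-2}\iint r(|\phi_t|+|\phi_r|)\,e=0.$$
Testing \eqref{virial} against $\phi$, we find that $\eta^{-2}\iint\phi\,rv^2$ vanishes in the same double limit.

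Next we test \eqref{equi} against $\phi\cos U_\lambda$. We have $r\partial_r\cos U_\lambda=S_\lambda^2$ and $|r\partial_t\cos U_\lambda|\lesssim|\lambda'|=o(1)$. The resulting coefficient of $\phi\,rw^2$ is
$$\cos U_\lambda\cos\Psi+\tfrac12S_\lambda^2\geq\tfrac12-o(1),$$
and that of $\phi\,rv^2$ is bounded. So $\eta^{-2}\iint\phi\,rw^2$ also vanishes in the double limit. Thus $\mathfrak m(\{r=0\})=0$.

\emph{Step 3. No outgoing energy.} We have $rvw=\frac r2(v+w)^2-e$. By Lemma \ref{L:limit} and Step 2, $\eta^{-2}rvw\to-\mathfrak m$ weakly. Testing \eqref{energy} against $\theta(t-r)\chi(r/K)$ gives
$$\int\theta(t-r)\chi'(r/K)\,d\mathfrak m=0$$
for all $\theta$ and all $K>0$. Hence $\mathfrak m=0$.

Finally, by \eqref{energy}, the time derivative of $\int(e-W)\chi(r/K)dr$ is $o(\eta^2)$ in $L^1_{\rm loc}$. Together with \eqref{Wsmall}, this makes the convergence locally uniform in $t$.
\end{proof}

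\subsection{End of the proof}
By Lemma \ref{L:strong}, $e_n(\rho_n)=o(\eta^2)$. Since equality holds in \eqref{stopping} at $\rho_n$, there is $t_0\in[-1,1]$ such that
$$\lambda(t_0)=(1+o(1))\,\eta/L.$$
By Lemmas \ref{L:strong} and \ref{L:coercive}, $\|(g,v)\|_{\Hbf(0,2)}=o(\eta)$ uniformly on $[-2,2]$. By \eqref{supbound}, Proposition \ref{P:momentum} applies to $\psi_n$ with $\eps=C\rho_n$. Here $|\log\eps|\approx L$ and $\eps^{3/2}=o(\eta)$. Moreover
$$\FF=(4+o(1))A_n\rho_n\geq a\rho_n.$$

Let $x(t)=\eta^{-1}\big(X(t)-\int\varphi\chi\,dr\big)$. We have $\Theta(\psi_n)=\Theta(U_\lambda)+\varphi+O(|g|+\varphi U_\lambda^2+\varphi^3)$ and $\int\Theta(U_\lambda)\chi\,dr=2\lambda|\log\lambda|+O(\lambda)$. Hence, uniformly on $[-2,2]$,
$$x=2\eta^{-1}\lambda|\log\lambda|+o(1).$$
By \eqref{sizes}, $|\log(\eta/L)|\sim L$. Therefore $x$ is bounded on $[-2,2]$, $x(t_0)=2+o(1)$, and $\lambda\gtrsim\eta/L$ wherever $x\geq1$.

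Reversing time if necessary, we assume $x'(t_0)\geq0$. Let $[t_0,t_1]$ be the largest such subinterval of $[t_0,t_0+1]$ on which $x\geq1$. On this interval, the upper bound in Proposition \ref{P:momentum} is $o(\eta)$. Thus
$$x'(t)\geq\frac{a\rho_n}\eta(t-t_0)-o(1),\qquad t_0\leq t\leq t_1.$$
It follows that $t_1=t_0+1$ and $x(t_1)\geq a\rho_n/(2\eta)\to\infty$. This contradicts the boundedness of $x$. Theorems \ref{T:rigidity} and \ref{T:main} are proved.\qed

\section{Two bubbles below the threshold}\label{S:sharp}
We prove Theorem \ref{T:sharp}. We may assume that $s=\frac32-\theta$, with $0<\theta\leq\frac14$. We construct a solution for small $t>0$ which blows up as $t$ decreases to $0$. The \emph{residual} of a function is the left-hand side of \eqref{WM} evaluated on it.

\subsection{Solutions with a prescribed scale on the axis}
The next lemma is of Cauchy--Kovalevskaya type. Its proof uses weighted norms as in \cite{Walter}.

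\begin{lemma}\label{L:inner}
There is $c>0$ with the following property. Let $\lambda$ be holomorphic for $|t-t_*|<\tau$ and real for real $t$. Assume that $|\lambda/\lambda_*-1|\leq\frac1{10}$, where $0<\lambda_*\leq c\tau$. Then \eqref{WM} has a smooth solution $U_{\lambda(t)}+g$ for $|t-t_*|\leq\tau/2$ and $r\leq c\tau$, with $g=O(r^3)$ at $r=0$ and
$$|(\tau\partial_t)^i(r\partial_r)^jg|\lesssim\mu r\quad(i,j\leq3),\qquad\text{where }\mu=\lambda_*\tau^{-2}\log(\tau/\lambda_*).$$
\end{lemma}
\begin{proof}
We may take $t_*=0$ and $\tau=1$. Let $\LL$ and $N$ be as in \eqref{renorm}, written at scale $\lambda(t)$ in the variable $r$. A right inverse of $-\LL$ is
$$\mathcal Gk(r)=S_\lambda(r)\int_0^r\frac1{r'S_\lambda(r')^2}\int_0^{r'}S_\lambda(r'')k(r'')\,r''dr''dr'.$$
We have $|S_\lambda|\approx S_{\lambda_*}$, and the functions $r^2S_{\lambda_*}$ and $r/S_{\lambda_*}$ are increasing. Hence
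$$|\mathcal Gk(r)|\lesssim r\int_0^r(r-r')\frac{|k(r')|}{r'}dr'.$$
For $|t|<3/4$ we have $|\partial_t^2U_\lambda|\lesssim S_{\lambda_*}$. Direct integration shows that $g_1=\mathcal G\partial_t^2U_\lambda$ satisfies $|g_1|\lesssim\lambda_*r\log(2+r/\lambda_*)$.

We look for $g=g_1+\mathcal Gk$ with $k=g_{tt}-N(g)$. The unknown $k$ is holomorphic in $t$ on the set where $\mathfrak d:=\frac23-|t|-Kr>0$, and its norm is $\|k\|=\sup\mathfrak d^{3/2}|k|/r$. Cauchy's estimates, applied under the integral sign, give
$$|\mathcal Gk|\lesssim r^{3/2}\|k\|,\qquad\|\partial_t^2\mathcal Gk\|\lesssim K^{-2}\|k\|.$$
Moreover $\|\partial_t^2g_1\|+\|N(g_1)\|\lesssim\mu$. On a ball of radius $C\mu$, the map $k\mapsto N(g)$ has Lipschitz constant $O(\mu\lambda_*^{-1/2})$. For $K$ large and $c$ small, we obtain a fixed point by contraction.

The bounds on $t$-derivatives follow from Cauchy's estimates, and those on $r$-derivatives from the equation. Smoothness at $r=0$ follows from elliptic regularity for $(U_\lambda+g-\pi)/r$ on $\RR^4$.
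\end{proof}

Solutions obtained for different $t_*$ coincide. Indeed, their difference is $rd$, where $d_{rr}+\frac3rd_r-d_{tt}=O(d)$ and $d(t,0)=0$. The energy estimate in the direction of increasing $r$ gives $d=0$.

\subsection{An oscillating inner bubble}
Let $m$ be a large integer. Lemma \ref{L:inner} with scale $t^m$, followed by the symmetry $\psi\mapsto\pi-\psi$, gives a solution
$$\varphi=Q(r/t^m)+O(t^{m-3}r),\qquad r\leq2t^2,$$
for small $t>0$. Its slope at the origin is $A(t)=2t^{-m}$.

Let $P$ be an integer much larger than $m$, and set
$$\tau=t^P,\qquad\vartheta=\frac{t^{1-P}}{1-P},\qquad\lambda=A\tau^2(2+\sin\vartheta)^2.$$
Note that $\vartheta'=1/\tau$. The notation $O_*$ allows a factor $C_Pt^{-C}$, where the exponent $C$ does not depend on $P$. We have
\begin{equation}\label{friction}
(\lambda')^2/\lambda=4A\cos^2\vartheta+O_*(\tau)=2A+\partial_t(A\tau\sin2\vartheta)+O_*(\tau).
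\end{equation}
Lemma \ref{L:inner} applies to $\lambda$ on discs whose radius is a small multiple of $\tau$. After decreasing $c$, it gives a solution $\psi^\sharp=U_\lambda+O_*(r)$ for $r\leq2c\tau$.

For $r>0$, \eqref{WM} is a one-dimensional wave equation with Lipschitz nonlinearity, in which $r$ may be taken as the evolution variable. So $\psi^\sharp$ extends to a smooth solution for $r\leq2t^m$. Our aim is to show that it is close to $\varphi$ when $r\approx t^m$.

Let $\psi^\flat=\varphi+\chi(r/(c\tau))(\psi^\sharp-\varphi)$. Its residual $\Res$ is supported in $c\tau\leq r\leq2c\tau$, and $|\Res|+\tau|\Res_t|=O_*(1/\tau)$. The choice of $\lambda$ is made to ensure
\begin{equation}\label{moment}
\int\Res\,dr=\partial_tO_*(\tau)+O_*(\tau).
\end{equation}
To prove this, note that for any function $\psi$, the product of its residual with $\Theta'(\psi)$ is
$$\partial_t^2\Theta(\psi)-\partial_r\big(w\Theta'(\psi)\big)+\tfrac12(\psi_t^2-w^2)\sin\psi,\qquad w=\psi_r+r^{-1}\sin\psi.$$
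Subtract this expression for $\varphi$ from the one for $\psi^\flat$, and integrate over $r\leq2c\tau$. In this region
$$\sin\psi^\flat=S_\lambda+O_*(r),\qquad\psi_t^\flat=\frac{\lambda'}\lambda S_\lambda+O_*(r/\tau),\qquad w^\flat=O_*(1),$$
with $S_\lambda=O_*(\tau^2/r)$ and $\lambda'/\lambda=O_*(1/\tau)$. The first term gives $\partial_tO_*(\tau)$. The second gives $-2A$, because at $r=0$ the quantity $w\Theta'$ equals $0$ for $\psi^\flat$ and $2A$ for $\varphi$. The third gives $(\lambda')^2/\lambda+O_*(\tau^2)$, because $\int S^3=2$. Finally $\Theta'(\psi^\flat)=1+O_*(\tau^2)$ on the support of $\Res$. So \eqref{moment} follows from \eqref{friction}.

\subsection{Propagation to the scale of the second bubble}
Write $\psi^\sharp=\psi^\flat+rd$. Then $d=0$ for $r\leq c\tau$, and
\begin{equation}\label{eqd}
d_{rr}+\frac3rd_r-d_{tt}=\frac\Res r-\frac{f(\psi^\flat+rd)-f(\psi^\flat)}{r^3}.
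\end{equation}
We estimate $d$ for $t\approx t_*$ and $r\lesssim t_*^m$. By finite speed of propagation in $r$, we may multiply $\Res$ by a smooth cutoff in $t/t_*$. This preserves \eqref{moment}, and $d$ is then supported in $t\approx t_*$, $r\geq c\tau$.

Take the Fourier transform in $t$. The Duhamel kernel of \eqref{eqd} is
$$\mathcal K(r,r',\xi)=\frac{r'}2\Big(j_1(\xi r)j_2(\xi r')-\frac{r'^2}{r^2}j_1(\xi r')j_2(\xi r)\Big),\qquad r'\leq r,$$
where $j_1(x)=2J_1(x)/x$ and $j_2(x)=-\frac\pi2|x|Y_1(|x|)$ are defined by Bessel functions. With $\langle x\rangle=(1+x^2)^{1/2}$, the standard bounds give $|j_1|\lesssim\langle x\rangle^{-3/2}$ and $|j_2-1|\lesssim|x|^\theta\langle x\rangle^{1/2-\theta}$. Since $r'/r\leq\langle\xi r'\rangle/\langle\xi r\rangle$, we get
\begin{equation}\label{kernel}
\mathcal K=\frac{r'}2j_1(\xi r)+O\Big(r'(r'/r)^\theta\langle\xi r\rangle^{-s}\langle\xi r'\rangle^{1/2}\Big).
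\end{equation}
Applying $r\partial_r$ costs a factor $\langle\xi r\rangle$ in these bounds. Define
$$\mathsf n(r)=\|\langle r\xi\rangle^s\hat d\|_{L^2_\xi}+\|\langle r\xi\rangle^{s-1}r\hat d_r\|_{L^2_\xi}.$$

The source $\Res/r$ contributes $O_*((\tau/r)^\theta)$ to $\mathsf n(r)$. For $r\lesssim\tau$, and for the error term in \eqref{kernel}, this follows from the size of $\Res$. For the main term and larger $r$, note that $\int\Res\,dr$ is $O_*(1)$ in $L^2_t$ and, by \eqref{moment}, $O_*(\tau)$ in $H^{-1}_t$. It is therefore $O_*(\tau^\theta)$ in $H^{-\theta}_t$, and we conclude with $\langle r\xi\rangle^{-\theta}\leq r^{-\theta}\langle\xi\rangle^{-\theta}$.

As long as $\mathsf n(r)\leq r^{-1/4}$, Sobolev's inequality gives $|rd|\lesssim r^{1/4}$. On the support of $d$, for $P$ large, $|\psi^\flat|+r|\psi^\flat_t|\lesssim r^{1/4}+rt_*^{-m}$. We estimate the nonlinear term of \eqref{eqd}, and $r\partial_t$ of it, in $L^2_t$. Since $f$ vanishes to third order at $0$, \eqref{kernel} gives
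$$\mathsf n(r)\leq O_*\big((\tau/r)^\theta\big)+C\int_0^r\big(r'^{1/2}+r'^2t_*^{-2m}\big)\mathsf n(r')\frac{dr'}{r'}.$$
By Gr\"onwall's lemma,
\begin{equation}\label{dsmall}
\mathsf n(r)=O_*\big((\tau/r)^\theta\big),\qquad r\lesssim t_*^m.
\end{equation}
This closes the bootstrap if $P$ is large. In particular, for $r\approx t_*^m$, the pair $(\psi^\sharp-\varphi,\partial_r(\psi^\sharp-\varphi))$ is $O(t_*^{P\theta-C})$ in $H_t^s\times H_t^{s-1}$ on $t\approx t_*$.

\subsection{End of the construction}
For $0<t\leq t_0$, with $t_0$ small, set
$$\psi^{\rm a}=\pi+\chi(r/t^2)\big(\varphi+\chi(r/t^m)(\psi^\sharp-\varphi)-\pi\big),$$
and let $\psi^{\rm a}=\pi$ for $t\leq0$. Let $\Res^{\rm a}$ be its residual, multiplied by a cutoff in $t$ equal to $1$ for $t\leq t_0/2$ and to $0$ for $t\geq3t_0/4$. It is supported where $r\approx t^2$ or $r\approx t^m$. In the first region, $|\Res^{\rm a}|+|\Res^{\rm a}_t|\lesssim t^{m-7}$. In the second we use \eqref{dsmall}. Given $B$, we can thus choose $m$, and then $P$, so that
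$$\|\Res^{\rm a}(\cdot,r)\|_{H_t^{s-1}}\lesssim r^B.$$

We look for $\psi=\psi^{\rm a}+h$ for $r\leq r_0:=t_0/10$, where
\begin{equation}\label{eqh}
h_{rr}+\frac1rh_r-h_{tt}=\frac{\sin(2\psi^{\rm a}+2h)-\sin2\psi^{\rm a}}{2r^2}+\Res^{\rm a}.
\end{equation}
The norm $\mathsf e(r)=\|(h_t,h_r,h/r)\|_{L^2_t}$ satisfies $\mathsf e'\leq C_0\mathsf e/r+\|\Res^{\rm a}\|_{L^2_t}$, with an absolute constant $C_0$. The same estimate holds for differences of solutions. Fix $B>C_0+3$, solve \eqref{eqh} with zero data at $r=r_1$, and let $r_1\to0$. We obtain a solution with $\mathsf e(r)\lesssim r^{B+1}$, which vanishes for $r<t^m$.

On the support of $h$ we have $\|\psi^{\rm a}_t\|_{L^2_t}\lesssim1/r$. So the right-hand side of \eqref{eqh} is $O(r^{B-2})$ in $H_t^{s-1}$. Hence $F=(\partial_r^2-\partial_t^2)(\sqrt rh)$ belongs to $L^1_rH_t^{s-1}$, and
$$(\partial_r\pm\partial_t)(\sqrt rh)(t,r)=\int_0^{r_0}\mathbf 1_{\{r>r'\}}F\big(t\pm(r-r'),r'\big)dr'.$$
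Multiplication by the indicator of a half-line is bounded on $H^{s-1}$, since $s-1<\frac12$. Thus $\vec\psi(t)$ is continuous in $t>0$ with values in $(H^s\times H^{s-1})_{\rm loc}(0,r_0)$. It is smooth near $r=0$.

Let $t_1=r_0/2$. We take as data $\vec\psi(t_1)$, unchanged for $r\leq3r_0/4$ and smoothly cut off to $(\pi,0)$ before $r=r_0$. By uniqueness and finite speed of propagation, the corresponding solution agrees with $\psi$ in the cone $r\leq t\leq t_1$. It exists for all $t\in(0,t_1]$, because no energy concentrates at $r=0$ at a positive time. The above estimates give
$$\sup_{r\leq t}\big|\psi(t,r)-U_{\lambda(t)}(r)-Q(r/t^m)\big|\to0\quad\text{as }t\to0,$$
with $\lambda(t)\ll t^m\ll t$. So the solution blows up at $t=0$, and comparison with Theorem A shows that $J=2$. Reversing time proves Theorem \ref{T:sharp}.\qed

\end{document}
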